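\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm,esint,a4wide}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\YM}{\mathrm{YM}}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\cs}{\mathrm{cs}}
\newcommand{\Ms}{\mathbf M}
\newcommand{\E}{\mathbf E}
\newcommand{\Hs}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\Sm}{\mathcal C^\infty}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
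\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Limits of Smooth Connections and Yang--Mills Minimizers\\ on a Fixed Bundle in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P$ be a principal bundle with compact, simple, simply connected group over a closed oriented Riemannian manifold of dimension $n\ge5$. We determine all limits of smooth connections on $P$ with bounded Yang--Mills energy, and the least energy needed to reach each of them. A limit consists of a weak connection in the sense of Petrache and Rivi\`ere and an integer rectifiable current of codimension $4$. Its cost is the energy of the connection plus $8\pi^2$ times the mass of the current. In particular every weak connection is a limit of smooth ones. We deduce an extension of Sedlacek's theorem to all dimensions. Every minimizing sequence on $P$ subconverges to a Yang--Mills connection, smooth off a closed rectifiable set of finite $(n-4)$-measure, together with a mass-minimizing current which carries all the lost energy and charge.
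\end{abstract}

\section{Introduction}

The first variational question in gauge theory is whether a given principal bundle $P$ over a closed Riemannian manifold $M^n$ carries a connection of least energy, that is, whether
\begin{equation}\label{inf}
\mathsf m(P):=\inf\Big\{\int_M|F_\nabla|^2\ :\ \nabla\text{ a smooth connection on }P\Big\}
\end{equation}
is attained. Up to the conformal dimension this has been understood since the early 1980s. For $n\le3$ a minimizer exists by Uhlenbeck's compactness theorem \cite{U1}. For $n=4$, Sedlacek \cite{Se} proved that a minimizing sequence subconverges, modulo gauge and away from finitely many points, to a Yang--Mills connection on a bundle which may differ from $P$.

For $n>4$ one expects the points to be replaced by a minimal variety of codimension $4$. Concentration on rectifiable sets of this codimension is known for sequences of \emph{solutions} of the Yang--Mills equation \cite{Ti,TT,NV}. The proofs rest on the monotonicity formula, which a minimizing sequence need not satisfy. To treat sequences subject only to an energy bound, Petrache and Rivi\`ere \cite{PR1,PR2} introduced the following space.

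\begin{definition}[Weak connections \cite{PR2}]
A $\g$-valued $1$-form $A$ on $M^n$ belongs to $\mathcal A_G(M)$ if $A\in L^2$, if $F_A:=dA+A\wedge A\in L^2$, and if for every $f\in C^\infty(M,\R^{n-4})$ the restriction of $A$ to almost every regular level set of $f$ is a Sobolev connection. The last condition means that locally on the level set there is a $G$-valued map $g\in W^{1,2}$ with $A^g:=g^{-1}dg+g^{-1}Ag\in W^{1,2}$.
\end{definition}

The main results of \cite{PR2} are the weak closure of $\mathcal A_G(M)$ under an energy bound and the density of connections with polyhedral singularities of codimension $5$. In dimension $5$ this space is the setting for the Plateau problem \cite{PR1} and for the regularity of stationary points \cite{CR}. Two things are missing if one wants to use it for \eqref{inf}. First, it could be too large, since the singularities of a weak connection might be impossible to remove at finite cost. Second, it does not remember $P$: the least energy in $\mathcal A_G(M)$ is zero. We settle both points in every dimension.

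\medskip

Throughout, $M$ is closed, connected and oriented, $n\ge5$, and $G$ is a compact, simple, simply connected matrix group, for instance $SU(r)$. We normalize the invariant inner product of $\g$ so that
\[
c(A):=-\frac1{8\pi^2}\langle F_A\wedge F_A\rangle
\]
is the Chern--Weil form of a generator $c$ of $H^4(BG;\Z)$. For $SU(r)$ we have $\langle X,Y\rangle=-\operatorname{tr}XY$ and $c=c_2$. We write $\YM(A)=\int_M|F_A|^2$, and we identify an integrable $4$-form $\alpha$ with the $(n-4)$-current $\varphi\mapsto\int\alpha\wedge\varphi$.

Every $G$-bundle $P$ has global sections of class $W^{1,2}$ (Lemma \ref{lem:global}). We denote by $\Sm(P)\subset\mathcal A_G(M)$ the set of forms which represent a smooth connection on $P$ in such a section.

\begin{theorem}[Weak density of smooth connections]\label{thm:density}
Let $P$ be any $G$-bundle over $M$. A form $A$ belongs to $\mathcal A_G(M)$ if and only if it is the weak $L^2$-limit of a sequence $A_j\in\Sm(P)$ of bounded energy. In that case one can arrange that $A_j\to A$ strongly in $L^2$ and
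\[
\limsup_{j\to\infty}\YM(A_j)\le C(M,P)\,\big(1+\YM(A)\big).
\]
\end{theorem}

The bundle is recovered by recording the defect in the convergence of $c(A_j)$. The next definition is modelled on the ideal connections of four-dimensional gauge theory and on the generalized instantons of Tian \cite{Ti}.

\begin{definition}[Ideal connections]\label{def:ideal}
An \emph{ideal connection} is a pair $(A,T)$, where $A\in\mathcal A_G(M)$ and $T$ is an integer rectifiable $(n-4)$-current of finite mass such that $\partial(c(A)+T)=0$. Its energy is
\[
\E(A,T):=\YM(A)+8\pi^2\,\Ms(T).
\]
We write $(A_j,T_j)\wto(A,T)$ if the energies are bounded, $A_j\wto A$ in $L^2$, and $c(A_j)+T_j\wto c(A)+T$ as currents.
\end{definition}

Each ideal connection has a characteristic class $[A,T]\in H^4(M;\Z)$, constructed in Section \ref{sec:class}. Its image in real cohomology is the class of the cycle $c(A)+T$. This determines it when $H^4(M;\Z)$ has no torsion.

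\begin{theorem}[The limits of smooth connections]\label{thm:main}
Let $P$ be a $G$-bundle over $M$.
\begin{enumerate}
\item[(i)] Smooth connections on $P$ of bounded energy can be represented by forms in $\Sm(P)$ which are bounded in $L^2$. If $A_j\in\Sm(P)$ has bounded energy and $A_j\wto A$ in $L^2$, then along a subsequence $(A_j,0)\wto(A,T)$ for an ideal connection with $[A,T]=c(P)$, and
\begin{equation}\label{lower}
|F_{A_j}|^2\vol\ \wto\ \mu\ \ge\ |F_A|^2\vol+8\pi^2\|T\|.
\end{equation}
\item[(ii)] For every ideal connection with $[A,T]=c(P)$ there are $A_j\in\Sm(P)$ such that
\[
(A_j,0)\wto(A,T),\qquad \|A_j-A\|_{L^2}\to0,\qquad \YM(A_j)\to\E(A,T).
\]
\end{enumerate}
\end{theorem}

\begin{corollary}[Relaxed energy and strong closure]\label{cor:relax}
For every $A\in\mathcal A_G(M)$,
\[
\inf\Big\{\liminf_j\YM(A_j):A_j\in\Sm(P),\ A_j\wto A\Big\}=\YM(A)+8\pi^2\min\big\{\Ms(T):[A,T]=c(P)\big\}.
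\]
There are $A_j\in\Sm(P)$ with $A_j\to A$ and $F_{A_j}\to F_A$ strongly in $L^2$ if and only if $d\langle F_A\wedge F_A\rangle=0$ and $[A,0]=c(P)$.
\end{corollary}

We can now describe what the direct method produces for \eqref{inf}.

\begin{theorem}[Minimizers on a fixed bundle]\label{thm:min}
Every minimizing sequence for \eqref{inf} has a subsequence which converges, in suitable gauges, to a minimizer $(A,T)$ of $\E$ among the ideal connections of class $c(P)$, and
\[
\mathsf m(P)=\YM(A)+8\pi^2\Ms(T),\qquad |F_{A_j}|^2\vol\wto|F_A|^2\vol+8\pi^2\|T\|.
\]
Every minimizer $(A,T)$ has the following properties.
\begin{enumerate}
\item There is a closed $(n-4)$-rectifiable set $\mathcal S\supset\spt T$ with $\Hs^{n-4}(\mathcal S)\le\Ms(T)$, outside which $A$ is locally gauge equivalent to a smooth Yang--Mills connection.
\item $\Ms(T)\le\Ms(T+\partial R)$ for every integral current $R$. Hence $\spt T\setminus\spt\partial T$ is a smooth minimal submanifold outside a set of dimension at most $n-6$.
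\item In $M\setminus\spt\partial T$ the connection $A$ is stationary, and it is smooth up to gauge outside a relatively closed $\Hs^{n-4}$-null set.
\end{enumerate}
\end{theorem}

Let $\Omega$ be a smooth closed $(n-4)$-form such that $-\langle F\wedge F\rangle\wedge\Omega\le|F|^2\vol$ for all $\g$-valued $2$-forms $F$. The usual forms of K\"ahler, $G_2$ and $\mathrm{Spin}(7)$ geometry are examples. Equality holds exactly when $*F=-\Omega\wedge F$, which is the $\Omega$-instanton equation. Integration gives
\begin{equation}\label{topbound}
\mathsf m(P)\ge8\pi^2\big\langle c(P)\cup[\Omega],[M]\big\rangle.
\end{equation}

\begin{corollary}[Approximate instantons]\label{cor:inst}
Equality holds in \eqref{topbound} if and only if there is an ideal connection of class $c(P)$ in which $A$ is an $\Omega$-instanton and $T$ is calibrated by $\Omega$. Such a pair has the regularity stated in Theorem \ref{thm:min}.

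Suppose that $(M,\omega)$ is K\"ahler of complex dimension $d$, that $\Omega=\omega^{d-2}/(d-2)!$ and that $G=SU(r)$. Then equality implies that $c_2(P)=c_2(\mathcal E)+[Z]$ in $H^4(M;\R)$, for a polystable reflexive sheaf $\mathcal E$ and an effective analytic cycle $Z$. Conversely, equality holds if $c_2(P)\in H^4(M;\Z)$ is the class of an effective analytic cycle.
\end{corollary}

No holomorphic structure on $P$ is assumed here.

\begin{rmk}
The minimizer is not always a pure current. Take $\mathcal O(1)\oplus\mathcal O(-1)$ over $\mathbb{CP}^d$, $d\ge3$, and put $V=|\langle c_2\cup[\Omega],[M]\rangle|$. The standard split connection has energy $8\pi^2V/(d-1)$, whereas $F_A=0$ forces $\Ms(T)\ge V$. So Theorem \ref{thm:min} gives a non-flat Yang--Mills connection, possibly singular, for every metric in a $C^0$-neighbourhood of the Fubini--Study metric.
\end{rmk}

The model for these results is the theory of $W^{1,2}$ maps from $\mathbb B^3$ to $\mathbb S^2$. There the strong closure of smooth maps was found by Bethuel \cite{Be1}, and the relaxed energy by Bethuel, Brezis and Coron \cite{BBC} and by Giaquinta, Modica and Sou\v cek \cite{GMS}. See \cite{PaR,HaL,GM} for other dimensions and targets, and \cite{GMS,Lin} for partial regularity. For connections, smooth approximation in dimension $n>4$ has been obtained under smallness or vanishing conditions in Morrey norm \cite{TT,Sil,CR}. These conditions exclude topological singularities.

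The main difficulty is to connect the singularities of $A$ by an \emph{integer} current whose mass is linear in the energy. For maps to $\mathbb S^2$ one takes the preimage of a generic point \cite{ABL}. A connection has no level sets, and the failure of a linear bound of this kind underlies Bethuel's counterexample to weak density \cite{Be2}. We use the fact that holonomies are controlled by $L^1$-averages of the curvature, while the energy is an $L^2$-norm. The topological defects of all dyadic scales can therefore be summed by the maximal theorem.

We do not obtain codimension $5$ for the singular set, and we do not prove that $A$ is stationary across $\spt\partial T$. Stationarity can be lost in weak limits \cite{HLW}.

\begin{question}
For a minimizer $(A,T)$, is $\partial T=0$? Does the singular set of $A$ have dimension at most $n-5$?
\end{question}

\subsection{Structure of the proof}
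Section \ref{sec:gauges} contains elementary extension and gauge lemmas. In Section \ref{sec:lattice} we rebuild a weak connection from its holonomies at all dyadic scales at once, which gives a strong approximation together with the linear mass bound. Section \ref{sec:class} defines $[A,T]$. Parts (ii) and (i) of Theorem \ref{thm:main} are proved in Sections \ref{sec:approx} and \ref{sec:compact}, and minimizers are treated in Section \ref{sec:min}. Appendix \ref{app} contains the small-energy regularity lemma used there. We do not use the approximation and closure theorems of \cite{PR2}.

\subsection*{List of notations}
\begin{itemize}
\item $\cL$: the $\g$-valued $1$-forms on $M$ with $A\in L^2$ and $F_A\in L^2$.
\item $\Ms(T)$, $\|T\|$: the mass and the mass measure of a current.
\item $\CS(A)=-\frac1{8\pi^2}\langle A\wedge(dA+\frac23A\wedge A)\rangle$: the Chern--Simons form. If $A\in L^4$ and $dA\in L^2$, then $d\,\CS(A)=c(A)$.
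\item $\cs\in\R/\Z$: the Chern--Simons invariant of a connection on a closed oriented $3$-manifold.
\item $\pi$: the nearest point projection onto $M$, which is isometrically embedded in some $\R^N$. Forms on $M$ are averaged as ambient tensors.
\item $L^{(m)}$: the $m$-skeleton of a triangulation $L$.
\item $\mathcal M$: the Hardy--Littlewood maximal operator on $M$.
\end{itemize}

\section{Controlled gauges and extensions}\label{sec:gauges}

The constructions of Sections \ref{sec:gauges}--\ref{sec:approx} take place in $\cL$. In those sections we allow $A\in\cL$ in Definition \ref{def:ideal}, so that no slicing condition has to be checked for intermediate approximations.

We use three standard facts.
\begin{itemize}
\item If $A\in\cL$ and $g\in W^{1,2}(M,G)$, then $F_{A^g}=g^{-1}F_Ag$.
\item If $A,F\in L^2$ and $dA+A\wedge A=F$ outside a compact set of finite $\Hs^{n-4}$-measure, then the equation holds on $M$, because such a set has zero $W^{1,2}$-capacity.
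\item An $m$-dimensional flat chain supported in an $\Hs^m$-null set vanishes \cite[4.1.20]{Fed}. We call this the \emph{support theorem}. Integrable forms, rectifiable currents, normal currents and their boundaries are flat chains.
\end{itemize}

A \emph{Lipschitz connection} on a polyhedron is a $G$-bundle with locally Lipschitz transition maps, together with local connection forms which are flat cochains in Whitney's sense, that is, bounded forms with bounded differential. Such connections can be restricted to cells, glued along subcomplexes and pulled back by Lipschitz maps \cite{Wh}. On a smooth manifold the bundle is Lipschitz isomorphic to a smooth one. Mollifying the difference with a smooth reference connection then gives smooth connections which converge, together with their curvatures, in $L^p_{loc}$ for every $p<\infty$. We refer to this as \emph{smoothing}.

We call $A\in\cL$ \emph{regular} on an open set $U$ if locally in $U$ there is $g\in W^{1,2}$ such that $A^g$ and $dA^g$ are bounded. Two such gauges differ by a locally Lipschitz map. So $A$ determines a Lipschitz connection on a bundle over $U$.

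\begin{lemma}[Extension from a sphere]\label{lem:ext}
Let $1\le l\le n$. There is $\epsilon>0$, and for each $\Lambda$ a constant $C$, such that the following hold when $\kappa\le\Lambda$.
\begin{enumerate}
\item[(a)] If $l\le2$ or $\kappa\le\epsilon$, every $\kappa$-Lipschitz map $\mathbb S^l\to G$ has a $C\kappa$-Lipschitz extension to $\mathbb B^{l+1}$.
\item[(b)] Consider a Lipschitz connection over $\mathbb S^l$. Let $\kappa=\|F\|_{L^\infty}$ if $l\ge2$, and let $\kappa$ be the distance from its holonomy to $1$ if $l=1$. If $l\le3$ or $\kappa\le\epsilon$, the connection extends to a Lipschitz connection over $\mathbb B^{l+1}$ which satisfies $|B|+|F_B|\le C\kappa$ in some trivialization.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For small $\kappa$, take the cone in an exponential chart. Otherwise, by the Arzel\`a--Ascoli theorem, the map is uniformly close to one of finitely many fixed Lipschitz maps. These have Lipschitz extensions because $\pi_1(G)=\pi_2(G)=0$. Join the given map to the fixed one by short geodesics.

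(b) We first find a trivialization over $\mathbb S^l$ with $|B|\le C\kappa$. For $l=1$, take the constant form given by a shortest logarithm of the holonomy. For $l\ge2$, recall that a smooth connection on a convex set satisfies, in the radial gauge centred at $y$,
\begin{equation}\label{radial}
|B(x)|\le|x-y|\int_0^1|F|\big(y+t(x-y)\big)\,dt .
\end{equation}
By smoothing, each hemisphere has a Lipschitz trivialization with $|B|\le C\kappa$. The transition map on the equator $\mathbb S^{l-1}$ is $C\kappa$-Lipschitz. Extend it to one hemisphere by (a), decreasing $\epsilon$ if necessary, and use the extension to match the two trivializations.

The required connection is $\chi(|x|)\,(x/|x|)^*B$, where $\chi$ is a smooth function equal to $0$ near $0$ and to $1$ near $1$.
\end{proof}

We also use the projection lemma of Hardt and Lin \cite[Lemma 6.1 and the proof of Theorem 6.2]{HL}. Since $G$ is simply connected, for every matrix-valued $u\in W^{1,2}$ with values in a fixed ball there is a $G$-valued $\hat u\in W^{1,2}$ such that
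\begin{equation}\label{HL}
\hat u=u\ \text{ a.e. on }u^{-1}(G),\qquad \|d\hat u\|_{L^2}\le C\|du\|_{L^2}.
\end{equation}

\begin{lemma}[Global gauges]\label{lem:global}
For every smooth connection on $P$ there is a global $W^{1,2}$ section in which $\|A\|_{L^2}\le C(1+\|F\|_{L^2})$.
\end{lemma}

\begin{proof}
Take convex charts $V_1,\dots,V_m$ and compact sets $K_i\subset V_i$ which cover $M$. Square \eqref{radial} and integrate in $x$ and $y$. This gives sections $s_i$ over $V_i$ in which the connection form has $L^2$-norm at most $C\|F\|_{L^2}$.

Suppose that a section $s$ with the required bound is defined on a neighbourhood $U$ of $K_1\cup\dots\cup K_{i-1}$. On $U\cap V_i$ write $s=s_ig$, so that $\|dg\|_{L^2}\le C(1+\|F\|_{L^2})$. Let $\chi\in C_c^\infty(U)$ equal $1$ on a smaller neighbourhood $U'$, and apply \eqref{HL} to $u=\chi g$ on $V_i$. Then $s_i\hat u$ extends $s|_{U'}$ to $U'\cup V_i$ with the required bound.
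\end{proof}

\section{Replacement by holonomies and the tracking of singularities}\label{sec:lattice}

Fix $A\in\cL$. Put $h_k=2^{-k}$ and, for a large constant $R=R(M)$,
\[
f_k(x):=1+\fint_{B(x,Rh_k)}|F_A|,\qquad a_k(x):=\fint_{B(x,Rh_k)}|A| .
\]
These functions are dominated by $f^*:=1+\mathcal M|F_A|$ and $a^*:=\mathcal M|A|$, which lie in $L^2$. Constants in this section depend only on $M$ and $G$.

\begin{proposition}\label{prop:lattice}
There is $\epsilon_1>0$ with the following property. For $k\ge0$ there are a bi-Lipschitz triangulation $L_k$ of $M$, a form $B_k\in\cL$ which is regular outside $L_k^{(n-5)}$, and an integer rectifiable $(n-4)$-current $S_k$, such that:
\begin{enumerate}
\item[(a)] $B_k\to A$ and $F_{B_k}\to F_A$ in $L^2$;
\item[(b)] $\partial c(B_k)$ is an integer simplicial chain of $L_k$, the current $c(B_k)+S_k-c(A)$ is a cycle, and $\Ms(S_k)\to0$;
\item[(c)] if $h_k^2f_k(x)\le\epsilon_1$, then near $x$ the form $B_k$ is regular and $|F_{B_k}|\le Cf_k(x)$;
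\item[(d)] $L_k$ is a combinatorial manifold, its simplices are $C$-bi-Lipschitz images of regular simplices of side $h_k$, and each vertex lies in at most $C$ of them.
\end{enumerate}
Moreover there is an ideal connection $(A,S)$ with
\begin{equation}\label{linear}
\Ms(S)\le C\big(1+\YM(A)\big).
\end{equation}
\end{proposition}

Building a bundle cell by cell from the holonomies of edges goes back to L\"uscher \cite{Lu}. Holonomies between generic points were used for approximation by Tao and Tian \cite{TT}. Treating the scale as an extra variable and counting bad cells is borrowed from the theory of circle-valued maps \cite{BBM}.

\subsection{Choosing triangulations}

Fix a smooth triangulation $\iota:K\to M$. Let $K_k$ be the $k$-th iterate of Whitney's standard subdivision of $K$ \cite{Wh}. Its simplices have size comparable to $h_k$ and only finitely many shapes.

We triangulate $K\times(0,1]$ as follows. Place $K_k$ at height $h_k$. For each simplex $\sigma$ of $K_k$, in order of increasing dimension, cone the triangulated boundary of the prism $\sigma\times[h_{k+1},h_k]$ from its centre. Call the resulting complex $\cK$, and call $K\times[h_{k+1},h_k]$ its $k$-th \emph{slab}.

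For each vertex $v=(p,t)$ of $\cK$ we shall choose a point $x_v\in B(\iota(p),\eta t)\subset M$. Let $\hat\Phi:\cK\to\R^N$ be affine on simplices with $\hat\Phi(v)=x_v$, and put $\Phi=\pi\circ\hat\Phi$. We replace $K$ once and for all by a fine standard subdivision, and then fix $\eta$ small. For every choice of the points, $\Phi$ is then well defined and $C$-Lipschitz. Its restriction $\Phi_k$ to $K_k$ is $C^1$-close to $\iota$ on each simplex, and is therefore a $C$-bi-Lipschitz homeomorphism onto $M$ \cite[Theorems 8.8 and 9.6]{Mu}. We let $L_k$ be the image under $\Phi_k$ of the barycentric subdivision of $K_k$. Thus (d) holds.

For an edge or triangle $\rho$ of the $k$-th slab, fix a ball $D_\rho$ of radius $Ch_k$ which contains $\Phi(\rho)$ for all choices of the points. For an oriented edge $e$, parametrized by $[0,1]$, write $\Phi^*A=\alpha(t)\,dt$. When $\alpha\in L^1$, define the holonomy $U_e=u(1)$ by $u'=u\alpha$, $u(0)=1$.

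\begin{lemma}\label{lem:choice}
The points $x_v$ can be chosen so that for every edge or triangle $\rho$,
\begin{equation}\label{averages}
\fint_\rho w\circ\Phi\le C\fint_{D_\rho}w\qquad\text{for }\ w=|A|,\ |F_A|,\ \Big|A-\fint_{D_\rho}A\Big|,\ \Big|dA-\fint_{D_\rho}dA\Big|,
\end{equation}
and for every triangle $\Delta$ with consecutive edges $e_1,e_2,e_3$,
\begin{equation}\label{stokes}
\int_{\partial\Delta}\Phi^*A=\int_\Delta\Phi^*dA,\qquad \dist(U_{e_1}U_{e_2}U_{e_3},1)\le\int_\Delta|\Phi^*F_A| .
\end{equation}
\end{lemma}

\begin{proof}
Note that $dA\in L^1$. Let the $x_v$ be independent and uniformly distributed in their balls. A point of $\rho$ has a barycentric coordinate which is at least $1/3$. By varying the corresponding vertex we see that the law of its image has density at most $Ch_k^{-n}$. So \eqref{averages} holds in expectation, for every integrable $w\ge0$.

Both relations in \eqref{stokes} are classical for smooth forms. Mollification gives smooth forms $A_i\to A$ in $L^2$ with $dA_i\to dA$ and $F_{A_i}\to F_A$ in $L^1$. Along a subsequence these convergences hold almost surely in $L^1$ on $\partial\Delta$ and on $\Delta$. So \eqref{stokes} holds almost surely.

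Consider the left-hand sides of \eqref{averages} and the indicator functions of the events where \eqref{stokes} fails. Each of these variables depends on at most three points, and each point enters at most $C_0$ of them. Fix the points one at a time. By Markov's inequality, each can be fixed so that no conditional expectation grows by more than a factor $2C_0$. Every variable ends up bounded by $(2C_0)^3$ times its expectation.
\end{proof}

\subsection{Tame simplices}

Let $\xi_e\in\g$ be a shortest logarithm of $U_e$, with $\xi_{-e}=-\xi_e$. Then $|\xi_e|\le\min\{C,\int_e|\Phi^*A|\}$. In barycentric coordinates put
\[
W\xi=\sum_{e=[v,v']}\xi_e\,(\lambda_v\,d\lambda_{v'}-\lambda_{v'}\,d\lambda_v).
\]
This is Whitney's interpolation of the cochain $\xi$. Its holonomy along $e$ is $U_e$. We identify $K_k$ with $M$ by $\Phi_k$, and we call an $n$-simplex $\sigma$ of $K_k$ \emph{tame} if
\[
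\|F_{W\xi}\|_{L^\infty(\sigma)}\le1+\fint_\sigma|F_A| .
\]

\begin{lemma}\label{lem:tame}
Let $x$ be a Lebesgue point of $A$, $dA$ and $F_A$ at which $F_A=dA+A\wedge A$. Let $\sigma_k\ni x$ be an $n$-simplex of $K_k$. Then $W\xi\to A(x)$ and $F_{W\xi}\to F_A(x)$ uniformly on $\sigma_k$. In particular $\sigma_k$ is tame for large $k$.
\end{lemma}

\begin{proof}
Write $h=h_k$. On an edge $e$ of $\sigma_k$, \eqref{averages} gives $\int_0^1|\alpha-\bar\alpha|=o(h)$, where $\bar\alpha=O(h)$ is the value of $A(x)$ on the vector $\hat\Phi(e)$. Hence
\[
U_e=1+\int\alpha+\iint_{s<t}\alpha(s)\alpha(t)+O(h^3)=1+\int\alpha+\frac12\Big(\int\alpha\Big)^2+o(h^2),
\]
and so $\xi_e=\int_e\Phi^*A+o(h^2)$. By \eqref{stokes} and \eqref{averages}, the coboundary of $\xi$ on a triangle $\Delta\subset\sigma_k$ is the integral of the constant form $dA(x)$ over $\hat\Phi(\Delta)$, up to $o(h^2)$. Whitney's interpolation commutes with $d$ and reproduces constant forms, and $d\Phi=d\hat\Phi+O(h)$ on $\sigma_k$. Thus $W\xi\to A(x)$ and $dW\xi\to dA(x)$.
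\end{proof}

\subsection{Proof of Proposition \ref{prop:lattice}}

\textbf{Step 1.} \textit{A singular connection on $\cK$.}
Over the $1$-skeleton of $\cK$ and over all tame simplices, take the trivial bundle with the form $W\xi$. We treat each remaining simplex $\sigma$ in order of increasing dimension, after rescaling it to unit size.
\begin{itemize}
\item If $\dim\sigma\le4$, extend from $\partial\sigma$ by Lemma \ref{lem:ext}(b). Since $|\xi|\le C$, the constants $\Lambda$ which occur are uniformly bounded.
\item If $\dim\sigma\ge5$ and the connection on $\partial\sigma$ has no singularity and satisfies $\kappa\le\epsilon$, use the same lemma.
\item Otherwise, pull back the bundle and the connection by the radial projection from the barycentre of $\sigma$.
\end{itemize}
The result is a Lipschitz connection outside the union of the cells dual to the $5$-simplices of $\cK$.

Let $\sigma$ lie in the $k$-th slab and write $h=h_k$. If $\dim\sigma\le4$, then $|F|\le Ch^{-2}$ on $\sigma$. In dimension at least $5$, radial extension satisfies $\int_\sigma|F|^2\le Ch\int_{\partial\sigma}|F|^2$. Therefore
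\begin{equation}\label{rough}
\int_\sigma|F|^2\le Ch^{\dim\sigma-4}.
\end{equation}
Let $x$ be within distance $h$ of $\Phi(\sigma)$, and put $\kappa(x)=\min\{h^2f_k(x),\,ha_k(x)\}$. If $R$ is large, Lemma \ref{lem:choice} shows that the holonomy of each triangle of $\sigma$ is within $C\kappa(x)$ of $1$. On each face of $\sigma$ which belongs to a tame simplex we have $h^2|F|\le C\kappa(x)$. Here the bound by $h^2f_k$ comes from tameness, and the bound by $ha_k$ from $|\xi|\le C\min\{1,ha_k(x)\}$. Induction on the faces now gives, for a small $\epsilon_1$,
\begin{equation}\label{small}
\kappa(x)\le\epsilon_1\quad\Longrightarrow\quad\sigma\text{ contains no singularity, and }h^2|F|\le C\kappa(x)\text{ on }\sigma .
\end{equation}

\medskip

\textbf{Step 2.} \textit{A global section over $K_k$.}
A section is given over the edges and the tame simplices. We extend it to the other simplices $\sigma$ of $K_k$, again by increasing dimension. If the connection was extended radially to $\sigma$, pull back the section in the same way. Otherwise, in the trivialization provided by Lemma \ref{lem:ext}(b), the section over $\partial\sigma$ is a map $g:\partial\sigma\to G$, and $|dg|$ is bounded by a constant times the sum of the norms of the two connection forms. Extend $g$ by Lemma \ref{lem:ext}(a) when that lemma applies, as it always does for $\dim\sigma\le3$. In the remaining cases extend $g$ radially, which gives $\int_\sigma|dg|^2\le Ch\int_{\partial\sigma}|dg|^2$.

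Let $B_k$ be the connection form in this section, transferred to $M$ by $\Phi_k$. The induction of Step 1 applies again. After decreasing $\epsilon_1$, it gives for each $n$-simplex $\sigma$ and each $x\in\sigma$
\begin{equation}\label{formbound}
\int_\sigma|B_k|^2\le Ch^{n-2},\qquad\text{and}\qquad |B_k|\le Ca_k(x)\text{ on }\sigma\quad\text{if }ha_k(x)\le\epsilon_1 .
\end{equation}
The section is locally Lipschitz outside $L_k^{(n-4)}$, a set of zero capacity. Hence $B_k\in\cL$, and $B_k$ is regular outside $L_k^{(n-5)}$. Statement (c) follows from \eqref{small}.

\medskip

\textbf{Step 3.} \textit{Strong convergence.}
For each $n$-simplex $\sigma$ of $K_k$ we have
\[
\int_\sigma|F_{B_k}|^2\le C\int_\sigma(f^*)^2,\qquad \int_\sigma|B_k|^2\le C\int_\sigma(a^*)^2 .
\]
For the first bound, use \eqref{small} if $h^2\min_\sigma f_k\le\epsilon_1$, and \eqref{rough} otherwise. The second follows in the same way from \eqref{formbound}. By Lemma \ref{lem:tame}, the measure of the union of the simplices which are not tame tends to $0$. So do the integrals of $|B_k|^2$ and $|F_{B_k}|^2$ over this union. On tame simplices $|B_k|\le Ca^*$ and $|F_{B_k}|\le Cf^*$. Lemma \ref{lem:tame} and dominated convergence now give (a).

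\medskip

\textbf{Step 4.} \textit{Summing the singularities over all scales.}
For an oriented $5$-simplex $\tau$ of $\cK$, let $\nu(\tau)\in\Z$ be the characteristic number of the bundle over $\partial\tau$. It is the integral of the form $c$ over $\partial\tau$. Hence $\nu$ is a cocycle, and $|\nu|\le C$ because $|F|\le Ch^{-2}$ on $4$-simplices.

The flat cycle $\partial c(B_k)$ has dimension $n-5$ and is supported in the cells of $M$ dual to the $5$-simplices of $K_k$. By the constancy theorem and the support theorem it is a simplicial chain of $L_k$. Its multiplicity on the cell dual to $\tau$ is the characteristic number of a linking sphere, which is $\nu(\tau)$. Thus, up to a sign depending only on $n$, the chain $\partial c(B_k)$ is dual to $\nu|_{K_k}$.

The $k$-th slab is an oriented $(n+1)$-manifold with boundary. Let $Z_k$ be the integer $(n-4)$-chain in it which is dual to $\nu$. Since $\nu$ is a cocycle, $\partial Z_k$ consists of the chains dual to $\nu|_{K_k}$ and $\nu|_{K_{k+1}}$. With the appropriate orientation,
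\begin{equation}\label{telescope}
\partial\Phi_\#Z_k=\partial c(B_{k+1})-\partial c(B_k).
\end{equation}
If $\nu(\tau)\ne0$, then \eqref{small} shows that $f^*>\epsilon_1h_k^{-2}$ on a ball of radius $h_k$ centred in $\Phi(\tau)$. For fixed $k$ these balls have bounded overlap. Each dual cell has volume at most $Ch_k^{n-4}$. Hence
\begin{equation}\label{key}
\sum_{k\ge0}\Ms(\Phi_\#Z_k)\le C\sum_{k\ge0}h_k^{-4}\,\big|\{f^*>\epsilon_1h_k^{-2}\}\big|\le C\int_M(f^*)^2\le C\big(1+\YM(A)\big).
\end{equation}
So $S_k:=\sum_{l\ge k}\Phi_\#Z_l$ is integer rectifiable and $\Ms(S_k)\to0$. By (a), $c(B_l)\to c(A)$ in $L^1$. Summing \eqref{telescope} gives $\partial S_k=\partial c(A)-\partial c(B_k)$, which proves (b).

Finally, the bundle is trivial over the $3$-skeleton of $K_0$. Thus $\nu|_{K_0}$ is the coboundary of an integer cochain, namely the obstruction to extending a trivialization over the $4$-simplices. As $|\nu|\le C$, only finitely many cocycles $\nu|_{K_0}$ can occur. So there is an integer chain $T_0$ with $\partial T_0=-\partial c(B_0)$ and $\Ms(T_0)\le C$. Put $S=T_0-S_0$. Then $c(A)+S$ is a cycle, and \eqref{linear} follows from \eqref{key}. \hfill$\square$

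\section{The characteristic class of an ideal connection}\label{sec:class}

We first record how slices behave under weak convergence.

\begin{lemma}\label{lem:slices}
Let $X$ be an oriented manifold and $Y$ a Euclidean ball. Let $\alpha_j$ be forms on $X\times Y$ such that $\alpha_j$ and $d\alpha_j$ are bounded in $L^1$, and suppose that $\alpha_j\wto\alpha$ as currents. Denote the slices of $\alpha$ by $\alpha_y$. Given countably many test forms $\varphi$ on $X$, there is a subsequence such that
\[
\int_{X\times\{y\}}\alpha_j\wedge\varphi\longrightarrow\alpha_y(\varphi)\qquad\text{for a.e. }y\text{ and each of these }\varphi .
\]
\end{lemma}

\begin{proof}
The differential in $y$ of the left-hand side is, up to sign, the fibre integral of $d(\alpha_j\wedge\varphi)$. So these functions are bounded in $W^{1,1}(Y)$ and relatively compact in $L^1(Y)$. Their distributional limit is $\alpha_y(\varphi)$. Take a diagonal subsequence.
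\end{proof}

The lemma applies to every sequence in $\cL$ which converges weakly in $L^2$ with bounded energy, since $dA_j=F_{A_j}-A_j\wedge A_j$. We always use a dense family of test forms.

Call an ideal connection $(B,T)$ \emph{polyhedral} if $B$ is regular outside $\Sigma=L^{(n-5)}$ for some bi-Lipschitz triangulation $L$. Let $Q$ be the corresponding bundle over $M\setminus\Sigma$. There $c(B)$ is closed, so $T$ is a locally finite integral cycle, with a Poincar\'e dual $[T]\in H^4(M\setminus\Sigma;\Z)$. Duality gives an exact sequence
\[
0=H_{n-4}(\Sigma)\longrightarrow H^4(M;\Z)\longrightarrow H^4(M\setminus\Sigma;\Z)\longrightarrow H_{n-5}(\Sigma),
\]
whose last group is free. The class $c(Q)+[T]$ extends to $M$ over the reals, because $c(B)+T$ is a cycle in $M$. It therefore has a unique integral extension, which we call $[B,T]$. In particular $[B,0]=c(P)$ for $B\in\Sm(P)$. The next proof also shows that the choice of $\Sigma$ is immaterial.

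\begin{proposition}\label{prop:class}
The class $[A,T]$ extends uniquely to all ideal connections in such a way that $(A_j,T_j)\wto(A,T)$ implies $[A_j,T_j]=[A,T]$ for large $j$. Its real image is the class of $c(A)+T$, and $[A,T+Z]=[A,T]+[Z]$ for every integral cycle $Z$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} \textit{Reduction.}
We claim that if $(B_j,T_j)\wto(A,T)$ and the $(B_j,T_j)$ are polyhedral, then $[B_j,T_j]$ is eventually constant. By interlacing sequences, the final value then depends only on $(A,T)$, and we take it as the definition of $[A,T]$. Such sequences exist: take $(B_k,T+S_k)$ from Proposition \ref{prop:lattice}. These converge strongly, so every ideal connection is strongly close to polyhedral ones of the same class. This reduces continuity along general sequences to the claim. The other two assertions pass to the limit from the polyhedral case.

To prove the claim, note that the real images of $[B_j,T_j]$ converge and lie in a lattice. So they are eventually constant. If the claim fails, there are two subsequences with constant classes $\gamma\ne\gamma'$ whose difference is torsion.

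\medskip

\textbf{Step 2.} \textit{Detecting torsion.}
We use the universal coefficient theorem, and the fact that every class in $H_3(M;\Z)$ is represented by a manifold. They give a smooth map $\zeta:X\to M$ from a closed oriented $3$-manifold, an integer $p\ge2$, and a smooth singular chain $\Gamma$ with $\partial\Gamma=p\,\zeta_\#[X]$, such that
\[
\langle\gamma,\Gamma\rangle\ne\langle\gamma',\Gamma\rangle\quad\text{in }\Z/p\Z .
\]
For $y$ in a small ball $Y\subset\R^N$ centred at $0$, let $\Gamma_y$ and $\zeta_y$ be obtained by composing with $x\mapsto\pi(x+y)$. For a.e. $y$ the chain $\Gamma_y$ misses all the sets $\Sigma_j$, and slicing defines an integer intersection number $T_j\cdot\Gamma_y$. Put $w_j(y)=\int_{\Gamma_y}c(B_j)+T_j\cdot\Gamma_y$. Then
\begin{equation}\label{character}
\big\langle[B_j,T_j],\Gamma\big\rangle=w_j(y)-p\,\cs(\zeta_y^*B_j)\qquad\text{in }\R/p\Z .
\end{equation}
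For the bundle this is the defining relation between a differential character, its curvature and its class \cite{ChS}. For $T_j$ it is Poincar\'e duality: adding an integral boundary to $T_j$ changes the intersection number by a multiple of $p$.

For a smooth closed $4$-form $\Theta$, Stokes' formula expresses the derivative of $y\mapsto\int_{\Gamma_y}\Theta$ as an integral over $\partial\Gamma_y$. So this function has $W^{1,1}(Y)$-norm at most $C\|\Theta\|_{L^1}$. By regularizing the cycles $c(B_j)+T_j$ we see that $w_j$ is bounded in $BV(Y)$. Testing $w_j$ against a smooth function amounts to testing $c(B_j)+T_j$ against a smooth form. Hence the whole sequence $w_j$ converges in $L^1(Y)$. We may assume that it converges a.e.

\medskip

\textbf{Step 3.} \textit{Convergence of the Chern--Simons invariants.}
Apply Lemma \ref{lem:slices} to the pull-backs of $B_j$ by the submersion $(x,y)\mapsto\zeta_y(x)$, and use Fatou's lemma. For a.e. $y$, each of our two subsequences has a further subsequence along which $\zeta_y^*B_j\wto\zeta_y^*A$ in $L^2(X)$, with curvature bounded in $L^2(X)$. Fix such a $y$.

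By smoothing, we may suppose that these connections on $X$ are smooth in some gauge, at the cost of an error $o(1)$ in \eqref{character}. Uhlenbeck's compactness theorem in dimension $3$ \cite{U1} gives gauges $u_j$ in which they subconverge weakly in $W^{1,2}(X)$ to a form $\tilde A$. The invariant $\cs$ is continuous under this convergence. The $u_j$ are bounded in $W^{1,2}$, so $\tilde A$ is gauge equivalent to $\zeta_y^*A$.

The two limits $\tilde A,\tilde A'\in W^{1,2}$ are therefore related by a $W^{1,2}$ gauge transformation. This transformation is automatically of class $W^{2,2}$, so $\cs(\tilde A)=\cs(\tilde A')$. Now \eqref{character} gives $\langle\gamma,\Gamma\rangle=\langle\gamma',\Gamma\rangle$, a contradiction.
\end{proof}

\section{The approximation theorem}\label{sec:approx}

In this section we prove Theorem \ref{thm:main}(ii). We need two operations. One turns a piece of current into curvature, and the other removes singularities which carry no charge.

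\subsection{Inserting instantons along a cell}

The next lemma is the analogue of the dipole construction of Brezis, Coron and Lieb \cite{BCL}.

\begin{lemma}\label{lem:dipole}
Let $D\subset\R^{n-4}$ be an open ball or simplex, and let $q\in\Z$. Let $\psi$ be a $\lambda$-bi-Lipschitz map from a neighbourhood of $D\times\{0\}$ in $D\times\R^4$ onto an open subset of $M$ on which $A\in\cL$ is regular. Then there are $A_j\in\cL$, regular wherever $A$ is except on $\psi(\partial D)$, with the following properties: $A_j\to A$ in $L^2$, the currents $c(A_j)-c(A)-q\,\psi_\#[D]$ are cycles which tend weakly to $0$, and
\[
\limsup_j\YM(A_j)\le\YM(A)+8\pi^2\lambda^{n+4}|q|\,\Hs^{n-4}(D).
\]
\end{lemma}

\begin{proof}
The group $G$ has instantons of charge $\pm1$ and energy $8\pi^2$ on $\R^4$, coming from the subgroup $SU(2)$ of a long root \cite{AHS}. Given $\delta>0$, cut off $|q|$ of them far from their centres and rescale. We obtain a smooth connection of charge $q$ and energy at most $8\pi^2|q|+\delta$ which is flat on $\{|z|>1/3\}$. Take a parallel section there, and extend it to $\R^4\setminus\{0\}$ so that it is homogeneous of degree $0$ near the origin. The resulting form $I$ satisfies
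\[
I=0\ \text{ for }|z|>1/3,\qquad |I|\le C/|z|,\qquad c(I)=d\,\CS(I)+q\,\delta_0 .
\]
We orient the factor $\R^4$ so that $\delta_0$ pulls back to the current $[D]$. Constants below may depend on $q$ and $\delta$.

We work in the coordinates $(y,z)$ given by $\psi$. On a contractible neighbourhood of $D\times\{0\}$ there is a gauge $u$ in which $B=A^u$ and $F_B$ are locally bounded. Choose a $1$-Lipschitz function $\rho$ on $\overline D$, positive in $D$ and zero on $\partial D$. We take it so small that $\{y\in D,\ |z|\le\rho(y)\}$ lies in that neighbourhood, and that $\rho|B|+\rho^2|F_B|\le1$ on this set. For $0<\epsilon<1$ put
\[
\theta=\frac{z}{\epsilon\rho(y)},\qquad N_\epsilon=\{|\theta|<1\},\qquad B_\epsilon=\chi(|\theta|)\,B+\theta^*I ,
\]
where $\chi$ is a smooth cutoff with $\chi=0$ on $[0,1/2]$ and $\chi=1$ near $1$. Define $A_\epsilon=A+u(B_\epsilon-B)u^{-1}$ on $N_\epsilon$, and $A_\epsilon=A$ elsewhere.

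On $N_\epsilon$ we have $|B_\epsilon-B|\le C/|z|$, so $\|A_\epsilon-A\|_{L^2}\le C\epsilon$. The operator norm of $d\theta$ is at most $(1+\epsilon)/(\epsilon\rho)$. Hence the Euclidean energy in $\{|\theta|<1/2\}$ is at most $(1+\epsilon)^4(8\pi^2|q|+\delta)\Hs^{n-4}(D)$. In the rest of $N_\epsilon$ the curvature is $\chi F_B+d\chi\wedge B+(\chi^2-\chi)B\wedge B$. It is bounded by $C\epsilon^{-1}\rho^{-2}$, so its energy is at most $C\epsilon^2$. The set $\psi(\overline D)$ has zero capacity, so $A_\epsilon\in\cL$. Near $D$ the connection is the pull-back of a smooth one by a locally Lipschitz map, so it is regular.

Let $\beta=\CS(B_\epsilon)-\CS(B)$ on $N_\epsilon$, extended by zero. Then $|\beta|\le C|z|^{-3}$, so $\|\beta\|_{L^1}\le C\epsilon$. Outside $\psi(\partial D)$ we have
\[
c(A_\epsilon)-c(A)-q\,\psi_\#[D]=d\beta .
\]
By the support theorem this identity holds on all of $M$. Let $\epsilon\to0$ and then $\delta\to0$.
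\end{proof}

\subsection{Removing singularities without charge}

The following argument adapts White's treatment of homotopy classes of maps \cite{W1}; see also \cite{HaL}.

\begin{lemma}\label{lem:remove}
Let $(A,0)$ be a polyhedral ideal connection with $[A,0]=c(P)$. Then there are $A_j\in\Sm(P)$ with $A_j\to A$ and $F_{A_j}\to F_A$ in $L^2$.
\end{lemma}

\begin{proof}
Let $\Sigma=L^{(n-5)}$, and let $X$ be the dual $4$-skeleton. Each $n$-simplex of the barycentric subdivision of $L$ is the join of an $(n-5)$-simplex in $\Sigma$ and a $4$-simplex in $X$. We write its points as $(1-s)a+sb$, with $a\in\Sigma$ and $b\in X$. The function $s$ is Lipschitz on $M$. For $s\le1/2$ the volume element is comparable to $s^4\,ds\,da\,db$.

The set $M\setminus\Sigma$ deformation retracts onto $X$. Since $BG$ is $3$-connected and $\pi_4(BG)=\Z$, bundles over a $4$-complex are classified by $c$. So the bundle determined by $A$ on $M\setminus\Sigma$ is isomorphic to the restriction of $P$, by a locally Lipschitz isomorphism.

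Fix a small $\delta>0$. Interpolation with a smooth connection gives a Lipschitz connection on $P$ which agrees with ours on $\{s\ge\delta/2\}$. The section in which $A$ is written extends from $\{s\ge\delta/2\}$ to a global $W^{1,2}$ section of $P$. Indeed, compare it with a section from Lemma \ref{lem:global}, cut off the resulting $G$-valued map, and use \eqref{HL}. Let $\tilde A$ be the form obtained in this way.

For $0<t<\delta$, let $\phi:M\to M$ be the identity on $\{s\ge\delta\}$. On $\{s\le\delta\}$ let it keep $a,b$ and replace $s$ by $\tilde s=\min\{\delta,\delta s/t\}$. Then $\phi$ is Lipschitz and homotopic to the identity, and $|d\phi|\le C\tilde s/s$. For a.e. $\delta$ the section is of class $W^{1,2}$ on $\{s=\delta\}$. Thus $\phi^*\tilde A$ represents a Lipschitz connection on $\phi^*P\cong P$ in a $W^{1,2}$ section.

Put $e(A)=|A|^2+|F_A|^2$. Changing variables, we find
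\[
\int_{\{t<s<\delta\}}e(\phi^*\tilde A)\le C\delta\int_{\{s=\delta\}}e(A),\qquad
\int_{\{s<t\}}e(\phi^*\tilde A)\le C\Big(\frac\delta t\Big)^4\Big(\frac t\delta\Big)^5\int_Me(\tilde A).
\]
Since $e(A)$ is integrable, the first bound tends to $0$ along a sequence of admissible $\delta\to0$. For fixed $\delta$ the second tends to $0$ with $t$. So $A$ is a strong limit of Lipschitz connections on $P$, and smoothing completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(ii)}

Say that $(A_j,T_j)$ converges \emph{tightly} to $(A,T)$ if $(A_j,T_j)\wto(A,T)$, $A_j\to A$ in $L^2$, and $\limsup\E(A_j,T_j)\le\E(A,T)$. Weak convergence of currents of bounded mass is metrizable, so we may use diagonal sequences. It suffices to find a tight sequence $(A_j,0)$ with $A_j\in\Sm(P)$. The reverse inequality for the energies follows from part (i), which is proved independently in Section \ref{sec:compact}.

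\medskip

\textbf{Step 1.} \textit{Reduction to the polyhedral case.}
The pairs $(B_k,T+S_k)$ of Proposition \ref{prop:lattice} converge tightly to $(A,T)$, and they have class $c(P)$ for large $k$. So we may assume that $(A,T)$ is polyhedral, with singular set $\Sigma$.

\medskip

\textbf{Step 2.} \textit{Absorbing most of $T$ at the exact cost.}
Fix $\delta>0$. The current $T$ is carried by countably many $C^1$ submanifolds, and $\|T\|(\Sigma)=0$. Apply Vitali's covering theorem at the density points of its multiplicity and orientation, as in \cite[4.2.19]{Fed}. We obtain finitely many disjoint closed discs $\psi_i(\overline{D_i})\subset M\setminus\Sigma$, flat in $(1+\delta)$-bi-Lipschitz $C^1$ charts $\psi_i$, and integers $q_i$, such that
\[
T':=T-\sum_iq_i\,\psi_{i\#}[D_i]\qquad\text{satisfies}\qquad\Ms(T')\le\delta .
\]
Apply Lemma \ref{lem:dipole} to each disc. This gives ideal connections $(A'_j,T')\wto(A,T)$ with $A_j'\to A$ in $L^2$ and
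\[
\limsup_j\E(A'_j,T')\le\YM(A)+8\pi^2(1+\delta)^{2n}\big(\Ms(T)+\delta\big)+8\pi^2\delta .
\]
Letting $\delta\to0$, we get a sequence $(A_j,T_j)$ which converges tightly to $(A,T)$ and has $\Ms(T_j)\to0$.

\medskip

\textbf{Step 3.} \textit{Making the remainder simplicial.}
Apply Proposition \ref{prop:lattice} to each $A_j$, with $k$ large. We may thus assume, in addition, that $A_j$ is regular outside the $(n-5)$-skeleton of a triangulation $L$ as in (d), and that $\partial T_j$ is a simplicial chain of $L$. The triangulation depends on $j$.

Push $T_j$ to $L^{(n-4)}$ by radial projections from well-chosen centres, as in the deformation theorem \cite[4.2.9]{Fed}. This does not move $\partial T_j$. By (d), it multiplies the mass by at most a constant independent of $j$. The result is an integer simplicial chain, by the constancy theorem. So we may assume that $T_j$ is simplicial. We still have $\Ms(T_j)\to0$, and the convergence is still tight.

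\medskip

\textbf{Step 4.} \textit{Conclusion.}
The link of an $(n-4)$-simplex of $L$ is a combinatorial $3$-sphere with a bounded number of simplices. So each open $(n-4)$-simplex has a chart as in Lemma \ref{lem:dipole}, with $\lambda\le C$. Apply that lemma to each simplex of $T_j$. The total cost is at most $C\Ms(T_j)+o(1)$, which tends to $0$. We obtain polyhedral ideal connections $(A_j,0)$ which converge tightly to $(A,T)$. By Proposition \ref{prop:class} they have class $c(P)$ for large $j$. Lemma \ref{lem:remove} replaces them by elements of $\Sm(P)$. \hfill$\square$

\section{Compactness for smooth connections}\label{sec:compact}

\subsection{The limit in dimension $4$}

The following lemma is classical \cite{U1,U2,Se}; see also \cite{Ri}. We recall the argument in the form that we need.

\begin{lemma}\label{lem:4d}
Let $U\subset\R^4$ be a ball. Let $A_j$ represent smooth connections on $U$ in $W^{1,2}$ sections. Suppose that $A_j\wto A$ in $L^2$ and that $F_{A_j}$ is bounded in $L^2$. Then $A$ is a Sobolev connection and $F_{A_j}\wto F_A$ in $L^2$. Along a subsequence, $c(A_j)\wto c(A)+\sum_iq_i\delta_{x_i}$, where the sum is finite and $q_i\in\Z$.
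\end{lemma}

\begin{proof}
Pass to a subsequence along which $|F_{A_j}|^2$ and $c(A_j)$ converge as measures. Every point, except for finitely many $x_i$, has a neighbourhood with small energy. There \cite{U1} gives gauges $u_j$ such that $\tilde A_j=A_j^{u_j}$ is bounded in $W^{1,2}$. Since $du_j=u_j\tilde A_j-A_ju_j$, we may assume that $u_j\wto u$ in $W^{1,2}$ and a.e. Then $\tilde A_j\wto A^u$ in $W^{1,2}$ and strongly in $L^3$. Away from the $x_i$ it follows that $F_{A_j}\wto F_A$ and that $c(A_j)=d\,\CS(\tilde A_j)\wto c(A)$.

Points have zero capacity, and isolated singularities of Sobolev connections of finite energy are removable \cite[Theorem 2.1]{U2}. This gives the first two assertions.

It remains to see that the atom $q_i$ is an integer. Choose $r_j\in(\rho,2\rho)$ such that $r_j\int_{\partial B_{r_j}(x_i)}|F_{A_j}|^2$ is at most twice the energy in the annulus $B_{2\rho}(x_i)\setminus B_\rho(x_i)$. Let $j\to\infty$ and then $\rho\to0$. This quantity tends to $0$, so by compactness in dimension $3$ the invariant $\cs$ of the sphere tends to $0$ in $\R/\Z$. But this invariant is congruent to $\int_{B_{r_j}(x_i)}c(A_j)$, which tends to $q_i$.
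\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(i)}

The first sentence is Lemma \ref{lem:global}. Let $A_j\wto A$ be as in the statement. After passing to a subsequence, $|F_{A_j}|^2\vol\wto\mu$ and $c(A_j)\wto\Theta$, where $\Theta$ is a cycle of finite mass.

\medskip

\textbf{Step 1.} \textit{The limit is a weak connection.}
Consider a chart $U\times Y\subset\R^4\times\R^{n-4}$, and put $e_j(y)=\int_{U\times\{y\}}(|A_j|^2+|F_{A_j}|^2)$. These functions are bounded in $L^1(Y)$. Pass to the subsequence given by Lemma \ref{lem:slices} for $A_j$ and $c(A_j)$. For a.e. $y$ there are subsequences along which $e_j(y)$ is bounded, by Fatou's lemma. Along every such subsequence, $A_j|_y\wto A|_y$ in $L^2$ and $c(A_j)|_y\wto\Theta_y$ as measures.

By Lemma \ref{lem:4d}, $A|_y$ is a Sobolev connection with energy at most $C\liminf_je_j(y)$. Integrating in $y$ and permuting the coordinates, we find that $F_A\in L^2$. The same argument applies in charts adapted to the regular level sets of any $f\in C^\infty(M,\R^{n-4})$. Thus $A\in\mathcal A_G(M)$.

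For a test form $\varphi$ on $U$, put $b_j(y)=\int_{U\times\{y\}}(F_{A_j}-F_A)\wedge\varphi$. By Lemma \ref{lem:4d}, $b_j1_{\{e_j\le\Lambda\}}\to0$ a.e. for each $\Lambda$. Since $|\{e_j>\Lambda\}|\le C/\Lambda$, the functions $b_j$ tend to $0$ in measure. They are bounded in $L^2(Y)$, so they tend to $0$ in $L^1(Y)$. Hence $F_{A_j}\wto F_A$ in $L^2(M)$, and $\mu\ge|F_A|^2\vol$.

\medskip

\textbf{Step 2.} \textit{The defect is integer rectifiable.}
The current $T=\Theta-c(A)$ is a real flat chain of finite mass. By Step 1 and Lemma \ref{lem:4d}, in every chart almost all of its slices $T_y$ are finite sums of Dirac masses with integer weights. White's theorem \cite{W2} states that a flat chain of finite mass is rectifiable if almost all of its $0$-dimensional slices by coordinate planes are rectifiable. So $T$ is rectifiable. Its multiplicity agrees with that of its slices, and is therefore an integer. Thus $(A,T)$ is an ideal connection and $(A_j,0)\wto(A,T)$. Proposition \ref{prop:class} gives $[A,T]=c(P)$.

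\medskip

\textbf{Step 3.} \textit{The lower bound.}
In dimension $4$ we have $8\pi^2|c(A_j)|\le|F_{A_j}|^2$ pointwise. Take a chart in which the metric is within a factor $1+\delta$ of the Euclidean one, and let $0\le\varphi\in C_c(U\times Y)$. For $t>0$ and a.e. $y$,
\[
\liminf_j\Big(\int_{U\times\{y\}}\varphi|F_{A_j}|^2+t\,e_j(y)\Big)\ge8\pi^2\|\Theta_y\|(\varphi)\ge8\pi^2\|T_y\|(\varphi).
\]
Integrate in $y$, use Fatou's lemma, and let $t\to0$. With the coarea formula this gives
\[
\mu\ge(1-C\delta)\,8\pi^2\,\big|\langle dy_1\wedge\dots\wedge dy_{n-4},\vec T\rangle\big|\,\|T\| ,
\]
where $\vec T$ is the unit tangent $(n-4)$-vector of $T$. Apply this to a countable dense family of rotations of the chart, and let $\delta\to0$. We get $\mu\ge8\pi^2\|T\|$. Since $\|T\|$ is singular with respect to volume, \eqref{lower} follows. \hfill$\square$

\subsection{Proofs of Theorem \ref{thm:density} and Corollary \ref{cor:relax}}

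Weak limits of bounded energy belong to $\mathcal A_G(M)$ by Theorem \ref{thm:main}(i). Conversely, let $A\in\mathcal A_G(M)$ and take $S$ as in \eqref{linear}. The real image of $c(P)-[A,S]$ has norm at most $C(M,P)(1+\YM(A))$. The group $H^4(M;\Z)$ is finitely generated, so this class is dual to an integral cycle $Z$ whose mass obeys a bound of the same form. Then $[A,S+Z]=c(P)$, and Theorem \ref{thm:main}(ii) gives Theorem \ref{thm:density}.

The formula in Corollary \ref{cor:relax} follows from the two parts of Theorem \ref{thm:main}. The minimum is attained by the Federer--Fleming compactness theorem and Proposition \ref{prop:class}, since any two admissible currents differ by an integral cycle. If $A_j\to A$ and $F_{A_j}\to F_A$ strongly, then $T=0$ in part (i). Conversely, if $(A,0)$ is an ideal connection of class $c(P)$, the sequence of part (ii) satisfies $F_{A_j}\wto F_A$ and $\YM(A_j)\to\YM(A)$. So the curvatures converge strongly. \hfill$\square$

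\section{The minimization problem on a fixed bundle}\label{sec:min}

\begin{proof}[Proof of Theorem \ref{thm:min}]
\textbf{Step 1.} \textit{Existence and the energy identity.}
By Theorem \ref{thm:main}(i), a minimizing sequence subconverges to an ideal connection $(A,T)$ of class $c(P)$, with $\E(A,T)\le\mu(M)=\mathsf m(P)$. By part (ii), $\mathsf m(P)\le\E(A',T')$ for every ideal connection of that class, even if $A'$ is only assumed to lie in $\cL$. Hence $(A,T)$ is a minimizer and equality holds in \eqref{lower}.

From now on $(A,T)$ is any minimizer, and $\mu=|F_A|^2\vol+8\pi^2\|T\|$. Comparison with $(A,T+\partial R)$ gives the inequality in statement 2. The bound on the singular set of $T$ is Almgren's interior regularity theorem \cite{Alm}.

\medskip

\textbf{Step 2.} \textit{Monotonicity.}
Let $\phi_t$ be the flow of a smooth vector field $V$. The pairs $(\phi_t^*A,(\phi_{-t})_\#T)$ are ideal connections. By Proposition \ref{prop:class} they have class $c(P)$. Differentiating the energy at $t=0$ gives
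\[
\int_M\big(\dv V-\langle\mathsf Q,\nabla V\rangle\big)\,d\mu=0 .
\]
Here $\mathsf Q_{ij}=2\langle\iota_{e_i}F_A,\iota_{e_j}F_A\rangle/|F_A|^2$ on the absolutely continuous part of $\mu$, and $\mathsf Q$ is the projection onto the normal space of $T$ on the singular part. In both cases $\mathsf Q\ge0$ and $\operatorname{tr}\mathsf Q=4$. Test with radial fields, as in \cite{Pr}. It follows that $e^{Cr}r^{4-n}\mu(B_r(x))$ is nondecreasing for small $r$. Let $\vartheta(x)$ be its limit as $r\to0$.

\medskip

\textbf{Step 3.} \textit{Points of small density.}
Suppose that $\vartheta(x)<\epsilon_0$, with $\epsilon_0$ small. By monotonicity, $r^{4-n}\mu(B_r(y))\le C\epsilon_0$ for all balls in a neighbourhood of $x$. The density of $\|T\|$ is at least $1$ at $\|T\|$-a.e. point, so $T$ vanishes there.

By Lemma \ref{lem:eps}, near $x$ there is a gauge $u$ such that $B=A^u\in W^{1,2}\cap L^4$. Let $a$ be a smooth form supported there, and put $A_t=A+t\,uau^{-1}$. Then $c(A_t)-c(A)=d\big(\CS(B+ta)-\CS(B)\big)$. So $c(A_t)+T$ is a cycle, and $[A_t,T]=c(P)$ by continuity. Minimality shows that $B$ is a weak solution of the Yang--Mills equation. By the last part of Lemma \ref{lem:eps}, $B$ is smooth near $x$.

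In particular $\vartheta=0$ near $x$. So $\mathcal S=\{\vartheta\ge\epsilon_0\}$ is closed, and it contains $\spt T$. The measure $|F_A|^2\vol$ has zero $(n-4)$-density at $\Hs^{n-4}$-a.e. point. The same holds for $\|T\|$ outside the rectifiable set on which the multiplicity of $T$ is nonzero. Hence $\mathcal S$ is contained in that set up to an $\Hs^{n-4}$-null set. This proves statement 1.

\medskip

\textbf{Step 4.} \textit{Away from the boundary of $T$.}
If $V$ is supported in $M\setminus\spt\partial T$, then $(\phi_t^*A,T)$ is also an ideal connection of class $c(P)$. So $A$ is stationary in this open set. The arguments of Steps 2 and 3 which concern $A$ apply there to $|F_A|^2\vol$ alone. They show that $A$ is smooth up to gauge near each point where this measure has zero density. This proves statement 3.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inst}]
Apply the hypothesis on $\Omega$ to an anti-self-dual form on an oriented $4$-plane. This shows that $\Omega$ has comass at most $1$. For an ideal connection of class $c(P)$ we therefore have
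\[
\E(A,T)\ge8\pi^2\big(c(A)+T\big)(\Omega)=8\pi^2\big\langle c(P)\cup[\Omega],[M]\big\rangle,
\]
with equality exactly when $A$ is an $\Omega$-instanton and $T$ is calibrated. The first part follows because $\mathsf m(P)=\min\E$.

In the K\"ahler case, $A$ is then a Hermitian Yang--Mills connection of finite energy, smooth outside a closed set of finite $\Hs^{n-4}$-measure. By Bando and Siu \cite[Theorems 2 and 3]{BS}, its holomorphic bundle extends to a polystable reflexive sheaf $\mathcal E$, and the connection is smooth where $\mathcal E$ is locally free. The remaining set is analytic, of real codimension at least $6$. By the support theorem $c(A)$ is closed. It represents $c_2(\mathcal E)$, since it does so outside that set. Thus $T$ is a positive integral cycle, which is an effective analytic cycle by King's theorem \cite{Ki}. For the converse, use the ideal connection $(0,Z)$.
\end{proof}

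\appendix
\section{Gauges and regularity under a small Morrey norm}\label{app}

The lemma below is due to Meyer and Rivi\`ere \cite{MR} and to Tao and Tian \cite{TT} for connections which can be approximated by smooth ones with small Morrey norm. For weak connections in dimension $5$ it is due to Caniato and Rivi\`ere \cite{CR}. Here Proposition \ref{prop:lattice}(c) supplies the approximation, and the rest follows \cite{MR,TT}.

\begin{lemma}\label{lem:eps}
There is $\epsilon>0$ with the following property. Let $A\in\cL$ satisfy $r^{4-n}\int_{B_r(y)}|F_A|^2\le\epsilon^2$ for all balls in a neighbourhood of $x$. Then near $x$ there is $u\in W^{1,2}$ such that $B=A^u\in W^{1,2}\cap L^4$. If this form $B$ is a weak solution of the Yang--Mills equation, then it is smooth near $x$.
\end{lemma}

\begin{proof}
Put $[w]_{p,U}=\sup_{y,r}\big(r^{4-n}\int_{B_r(y)\cap U}|w|^p\big)^{1/p}$. Let $U$ be a small cube about $x$ in normal coordinates. For large $k$ we have $h_k^2f_k\le C\epsilon\le\epsilon_1$ near $\overline U$. By Proposition \ref{prop:lattice}(c), $B_k$ is regular there and
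\[
[F_{B_k}]_{2,U}\le C[f_k]_{2,U}\le C\epsilon .
\]
Smoothing preserves this bound, because the $L^{n/2}$-norm dominates $[\,\cdot\,]_{2,U}$.

By \cite[Theorem 4.6]{TT}, a smooth connection on a cube with $[F]_{2,U}$ small has a gauge in which it satisfies the Euclidean Coulomb condition and
\begin{equation}\label{coulomb}
[\nabla B]_{2,U}+[B]_{4,U}\le C[F]_{2,U}\le C\epsilon .
\end{equation}
The gauge transformations obtained for our sequence are bounded in $W^{1,2}$. A weak limit $u$ gives a Coulomb form $B=A^u$ with $[\nabla B]_{2,U}+[B]_{4,U}\le C\epsilon$.

If $U$ is small, the Yang--Mills equation for $B$ takes the form
\[
\Delta B=\dv X+Y,\qquad |X|\le\epsilon|\nabla B|+C|B|^2,\qquad |Y|\le C\big(|B||\nabla B|+|B|^3\big).
\]
For a ball $D_\rho\subset U$ put $N(\rho)=[\nabla B]_{2,D_\rho}+[B]_{4,D_\rho}$. By \eqref{coulomb} and H\"older's inequality, $[X]_{2,D_\rho}+[Y]_{4/3,D_\rho}\le C\epsilon N(\rho)$. Write $B$ on $D_\rho$ as a harmonic form plus the Newtonian potential of $\dv(1_{D_\rho}X)+1_{D_\rho}Y$. Singular integrals are bounded in these Morrey norms. By Adams' inequality \cite{Ad}, the Riesz potential of order one raises the exponent from $4/3$ to $2$ and from $2$ to $4$. Together with the interior estimates for harmonic functions, this gives
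\[
N(\theta\rho)\le C(\theta+\epsilon)N(\rho)\qquad\text{for }\theta\le1/2 .
\]
Given $\alpha<1$, choose $\theta$ and then $\epsilon$ small. Iteration gives $N(\rho)\le C\rho^\alpha$, locally uniformly in the centre. Adams' inequality now yields $B\in L^q_{loc}$ with $\frac1q=\frac12-\frac1{4-2\alpha}$. We fix $\alpha$ so that $q>3n$. The equation is then subcritical, and elliptic regularity shows that $B$ is smooth.
\end{proof}

\end{document}
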